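\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs,tabularx,array}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cc}{\mathsf c}
\newcommand{\tg}{\mathsf g}
\newcommand{\cl}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Second-harmonic scattering by solitary water waves:
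inelastic head-on collisions at finite amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that head-on collisions of solitary gravity waves are generically
inelastic for the full Euler equations in finite depth, with no smallness
assumption on either wave.  When the exponential tail of the slower wave
crosses the faster one, it generates a free second harmonic.  Its amplitude
\(W\) is determined by two stationary linear problems.  Away from resonances,
\(W\) must vanish if a solution converges to the same two waves in both time
directions at the rate of their overlap.  For spectrally stable waves,
convergence without a rate is enough.  For small waves with comparable decay
exponents \(\kappa_1,\kappa_2\),
\[
 W=-3\kappa_1\kappa_2+O(\kappa_1^{5/2}).
\]
Analytic continuation carries the obstruction along the global branch of
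solitary waves, which reaches arbitrarily close to stagnation.  It applies to
all but a discrete set of waves and, for each of the remaining waves, to all
but a discrete set of speeds of the slower wave.  Reflection of a stable wave
at a vertical wall is likewise inelastic outside a discrete set.  For small
waves of comparable size there are no exceptions, and no hypothesis on rate
or stability is needed.
\end{abstract}

\section{Introduction and main results}

Two classical integrable equations are limits of the Euler equations with a
free surface: the Korteweg--de Vries (KdV) equation for long waves, and the
cubic nonlinear Schr\"odinger equation for wave packets.  Their solitons leave
a collision with shape and speed unchanged.  The usual test of whether this
structure survives beyond the limit is due to Zakharov and Schulman \cite{ZS},
and asks whether resonant scattering coefficients vanish.  Sutherland and Yim
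\cite{SY} recently applied it to the Hamiltonian Dysthe equations.  They found
a nonzero six-wave coefficient and traced its leading term to the deep-water
Euler Hamiltonian.

An obstruction of that kind concerns a formal expansion about still water.  It
does not decide what happens to any particular solution, and the inelastic
collisions associated with it were observed numerically \cite{FD}.  Here we
treat collisions directly, in the Euler equations and at finite amplitude.
Two-dimensional deep water carries no solitary gravity waves \cite{IT}, so we
work in finite depth.

The question is whether two solitary waves can meet head-on and then separate
with only their positions changed.  Generically they cannot.  We first attach
a scattering coefficient to the pair and prove that an elastic collision
forces it to vanish.  We then evaluate it for small waves and continue it
analytically to large ones.  No description of the fluid during the collision
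is required.

\subsection{The second-harmonic obstruction}

Take gravity and depth equal to one.  A linear wave proportional to
\(e^{-ax}\), \(0<a<\pi/2\), has speed \(\pm\cc(a)\), where
\[
 \cc(a)=\sqrt{\tan a/a}.
\]
Let a solitary wave \(Q_1\) move right with speed \(c_1\) toward a solitary
wave \(Q_2\) moving left with speed \(c_2\ge c_1\).  Their decay exponents
satisfy \(\cc(\kappa_j)=c_j\).  Long before the collision, \(Q_2\) sees the
tail of \(Q_1\) growing like \(e^{\lambda t}\), where
\(\lambda=\kappa_1(c_1+c_2)\).  Quadratic terms produce the rate \(2\lambda\).
At this rate there is a free right-moving wave whose exponent \(\kappa_*\) is
given by
\begin{equation}
 \kappa_*\bigl(\cc(\kappa_*)+c_2\bigr)=2\lambda,
 \qquad \kappa_1<\kappa_*<\min(2\kappa_1,\pi/2).
 \label{eq:kstar}
\end{equation}
It appears behind \(Q_2\) with an amplitude \(W=W(Q_2,c_1)\).  This wave gives
a pole at \(\kappa_*\) in a spatial Laplace transform of the solution.  Two
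separating solitary waves give no pole there.  Hence an elastic collision
requires \(W=0\); the precise statement is Theorem~\ref{thm:criterion}.

\subsection{Inelasticity along the solitary-wave branch}

Theorem~\ref{thm:small} gives \(W=-3\kappa_1\kappa_2+O(\kappa_1^{5/2})\) for
small waves of comparable size.  Since \(W\) is meromorphic in \(c_1\) and
along the branch of solitary waves, its zeros are exceptional at every
amplitude.  The case \(Q_1=Q_2\), which describes reflection at a wall, is
included.

Theorem~\ref{thm:criterion} assumes that the solution approaches the two waves
as fast as their overlap decays.  We call such a collision \emph{tight}.
Theorem~\ref{thm:tight} shows that every elastic collision of spectrally
stable waves is tight.  Small waves are spectrally stable by a theorem of Pego
and Sun \cite{PS}.  These conclusions are collected in
Theorem~\ref{thm:main}.

\subsection{Relation to prior collision results and organization}

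Su and Mirie \cite{SM} found by a formal third-order expansion that small
solitary waves leave a head-on collision slightly tilted.  Byatt-Smith
\cite{BS} computed the resulting loss of amplitude, also formally.
Inelasticity is seen in experiments and computations \cite{Max,FR,CGHHS}.
The calculation in Appendix~\ref{app} is a version of the Su--Mirie expansion,
applied to a tail instead of a whole wave.  Rigorous long-wave approximations
\cite{SW,Wr} apply to small waves on finite time intervals.  Ming, Rousset, and
Tzvetkov \cite{MRT} constructed water waves with surface tension that approach
a sum of solitary waves in one time direction.  We know of no published proof
that a head-on collision is inelastic for the Euler equations, even at small
amplitude.

For model equations, inelasticity was proved by Martel and Merle \cite{MM11}
and by Martel, Merle, and Mizumachi \cite{MMM}.  The closest precedent is
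\cite{MM15}, where Martel and Merle exclude pure multi-solitons of the quartic
KdV equation by comparing the spatial tails imposed by the two time
directions.  We take that principle from them.  In a head-on collision of water
waves, the mode that gives the contradiction is of second order and lies
beneath the tail of the slower wave, so we isolate it by analytic
continuation.  Section~\ref{sec:tight} combines the monotonicity method of
\cite{MM01} with the weighted-norm method of \cite{PW}, as was done for a
two-way model in \cite{MPQ}.

Sections~\ref{sec:setting} and \ref{sec:linear} state the main theorem and
develop the linear theory.  Section~\ref{sec:criterion} proves the necessary
condition.  Sections~\ref{sec:small} and \ref{sec:branch} show that it
generically fails, and Section~\ref{sec:tight} removes the rate assumption for
stable waves.

\subsection{Notation guide}

Table~\ref{tab:notation} lists the symbols used in more than one section.

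\begin{table}[htbp]
\centering\small
\begin{tabularx}{\textwidth}{@{}p{0.22\textwidth}X@{}}
\toprule
Symbol & Meaning\\
\midrule
\(U=(\eta,q,\Psi)\) & Elevation, derivative of the surface potential, and
stream function\\
\(\cE,\ \cL_0,\ \cL\) & Euler operator and its linearizations at rest and at a
solitary wave; \(V=\cL-\cL_0\)\\
\(H_a\) & Smooth Sobolev functions with weight \(e^{ax}\)\\
\(\kappa,\ \sigma,\ \lambda\) & For a pair of waves: \(\kappa_1\),
\(c_1+c_2\), and \(\kappa\sigma\)\\
\(\Omega_c(a)\) & Free growth rate in \(H_a\), in a frame with velocity \(c\)\\
\(E[a],\ \ell_a,\ \Lambda_a\) & Right-moving mode, its amplitude functional,
and the corresponding source functional\\
\(\cl{a}{r}\) & Functions of size about \(e^{r\sigma t}\) in \(H_a\) as
\(t\to-\infty\)\\
\(\kappa_*,\ W\) & Exponent and amplitude of the free second harmonic\\
\bottomrule
\end{tabularx}
\caption{Recurring notation.}
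\label{tab:notation}
\end{table}

\section{Euler equations and solitary waves}
\label{sec:setting}

\subsection{Equations and weighted spaces}

The fluid occupies \(-1<y<\eta(t,x)\).  Its velocity is
\(\nabla\varphi=(\Psi_y,-\Psi_x)\), with \(\Psi=0\) on the bottom.  Put
\(q=\partial_x[\varphi(t,x,\eta)]\).  We flatten the domain to
\(S=\R\times(-1,0)\) by \(y=z+(1+z)\eta\), so that the physical derivatives are
\[
 D_x=\partial_x-\frac{(1+z)\eta_x}{1+\eta}\partial_z,\qquad
 D_y=\frac{\partial_z}{1+\eta}.
\]
A superscript \(0\) denotes the trace at \(z=0\).  The water-wave equations
\cite{Lannes} are \(\cE(U)=0\), where
\begin{equation}
\begin{aligned}
 \cE_1&=\eta_t+\Psi^0_x,&
 \cE_2&=q_t+\partial_x\Bigl[\eta+\frac{q^2}2
 -\frac{(\eta_xq-\Psi^0_x)^2}{2(1+\eta_x^2)}\Bigr],\\
 \cE_3&=(D_x^2+D_y^2)\Psi,&
 \cE_4&=(D_y\Psi-\eta_xD_x\Psi)^0-q.
\end{aligned}
\label{eq:Euler}
\end{equation}
They are invariant under changing the signs of \(q\) and \(\Psi\) together with
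the sign of either \(x\) or \(t\).  We write
\(\check U(x)=(\eta,-q,-\Psi)(-x)\).

Let \(\|f\|_{k,a}=\|e^{ax}f\|_{H^k}\), on \(\R\) or \(S\) according to the
component.  The space \(H_a\) consists of functions for which all these norms
are finite.  Bounded operators on \(H_a\) may lose finitely many derivatives.
A \emph{solution} means \(U\in C^\infty(\R;H_0)\) with \(\eta>-1\) and
\(\cE(U)=0\).

Because \(\Psi\) is kept as an unknown, the nonlinear terms in
\eqref{eq:Euler} are local and contain no time derivatives.  For functions
\(f,g\), the symbol \(O(fg)\) denotes a finite sum of products of derivatives
or traces of \(f\) and \(g\), with coefficients bounded together with all
derivatives.  On each cell \(I=\{n<x<n+1\}\), Sobolev interpolation gives
\begin{equation}
 \|O(f^2)\|_{H^k(I)}\le C\|f\|_{L^2(I)}\|f\|_{H^{k'}(I)}
 \label{eq:quad}
\end{equation}
for some \(k'\).  Thus a quadratic term can carry the weight on one factor and
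all derivatives on the other.

\subsection{Solitary waves and spectral stability}

A solitary wave is a solution \(Q(x-ct)\) with \(c>1\) and \(\eta>0\).  Its
exponent \(\kappa\in(0,\pi/2)\) is defined by \(\cc(\kappa)=c\).  In the frame
of the wave, let \(\cL\) and \(\cL_0\) be the linearizations of \(\cE\) at \(Q\)
and at \(0\).  Write \(\cL(\mu)\), \(\cL_0(\mu)\) when \(\partial_t\) is replaced
by \(\mu\).  An \emph{eigenvalue in \(H_a\)} is a \(\mu\) for which \(\cL(\mu)\)
has a kernel in \(H_a\).

The wave is \emph{spectrally stable} if, for some \(a\in(0,\kappa)\), its only
eigenvalue in \(H_a\) with \(\Re\mu\ge0\) is \(0\), and this eigenvalue has a
single Jordan block of length two.  We use the following published facts.

\begin{enumerate}[label=\textup{(S\arabic*)}]
\item A solitary wave and its derivatives decay exponentially, and its
horizontal fluid velocity is less than \(c\) \cite{AT,CS}.  The Taylor
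coefficient \(\tg\), which is minus the vertical pressure gradient at the
surface, is positive \cite{Lannes}.

\item There is a continuous curve \((Q_s,c_s)\), \(0<s<\infty\), of even
solitary waves.  It begins with the small-amplitude family and contains waves
arbitrarily close to stagnation.  Near each point it has a real-analytic
reparametrization in an unweighted H\"older space.  This is the
constant-density irrotational case of \cite[Theorem~1.1 and Section~6]{CWW}.

\item For sufficiently small \(\kappa\), the wave in the small-amplitude family
is spectrally stable.  It satisfies
\(\int\eta\dd x=\frac43\kappa+O(\kappa^{3/2})\) and, for any fixed number of
derivatives, \(|\partial_x^j\partial_z^iQ|\le C\kappa^{2+j}e^{-\kappa|x|/2}\)
\cite[Theorems~3.1 and 5.1]{PS}.
\end{enumerate}

\subsection{Main collision theorem}

Let \(Q_1,Q_2\) be solitary waves with speeds \(1<c_1\le c_2\).  An
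\emph{elastic head-on collision} is a solution \(U\) such that, for some
constants \(x_j^\pm\) and every \(k\),
\begin{equation}
 \bigl\|U(t)-Q_1(\cdot-c_1t-x_1^\pm)-\check Q_2(\cdot+c_2t-x_2^\pm)
 \bigr\|_{k,0}\longrightarrow0
 \qquad(t\to\pm\infty).
 \label{eq:elastic}
\end{equation}
It is \emph{tight} if these norms are \(O(e^{-\mu|t|})\) for every
\(\mu<\lambda=\kappa_1(c_1+c_2)\).  This is the decay rate of the product of the
two waves.

\begin{theorem}[Inelasticity of head-on collisions]
\label{thm:main}
There is a set \(\mathcal D\subset(0,\infty)\), with no accumulation point in
\((0,\infty)\), for which the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each \(s\notin\mathcal D\) there is a set
\(\Sigma_s\subset(1,c_s]\), accumulating at most at \(1\), such that no solitary
wave with speed in \((1,c_s]\setminus\Sigma_s\) has a tight elastic head-on
collision with \(Q_s\).

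\item If the two waves in \textup{(i)} are spectrally stable, they have no
elastic head-on collision at all.

\item If \(s\notin\mathcal D\) and \(Q_s\) is spectrally stable, two copies of
\(Q_s\) have no elastic head-on collision.  In particular, reflection of
\(Q_s\) at a vertical wall is not elastic.

\item For every \(K\ge1\) there is \(\eps_K>0\) such that two waves of the
small-amplitude family with \(\kappa_1\le\kappa_2\le K\kappa_1\) and
\(\kappa_1<\eps_K\) have no elastic head-on collision.
\end{enumerate}
\end{theorem}

\section{Linearized equations in weighted spaces}
\label{sec:linear}

In this section the frame velocity \(c\) may have either sign, and
\(|a|<\pi/2\).  Define
\[
 \Omega_c(a)=|a|\,\cc(a)-ca.
\]
This function is convex, since \(\cc\) is even and has nonnegative Taylor
coefficients.

\subsection{Linearization at rest}

In the laboratory frame, \(\cL_0U=f\) reads
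\begin{equation}
 \eta_t+\Psi_x^0=f_1,\qquad q_t+\eta_x=f_2,\qquad
 \Delta\Psi=f_3,\qquad \Psi_z^0-q=f_4.
 \label{eq:free}
\end{equation}
Apply the transform \(\int e^{\zeta x}(\cdot)\dd x\) with \(\zeta=a+\ii k\).
Since \(\cos\zeta\ne0\), the last two equations determine \(\Psi\) boundedly on
\(H_a\).  What remains is an evolution equation for \((\eta,q)\).  In the moving
frame its symbol has eigenvalues \(-c\zeta\pm\zeta\cc(\zeta)\).

For \(a>0\) and \(k\ge0\), the formula
\(\tan\zeta=(\sin2a+\ii\sinh2k)/(\cos2a+\cosh2k)\) gives
\(\arg\zeta\le\arg\tan\zeta<\pi/2\).  The partial fractions of
\(\tan\zeta/\zeta\) give \(|\cc(\zeta)|\le\cc(a)\).  Therefore
\begin{equation}
 0\le\Re\bigl(\zeta\cc(\zeta)\bigr)\le a\,\cc(a).
 \label{eq:symbol}
\end{equation}
The free group thus satisfies
\begin{equation}
 \|S_0(t)f\|_{k,a}\le Ce^{\Omega_c(a)t}\|f\|_{k+1,a},\qquad t\ge0.
 \label{eq:group}
\end{equation}
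In particular \(R_0(\mu)=\cL_0(\mu)^{-1}\) is bounded on \(H_a\) for
\(\Re\mu>\Omega_c(a)\).  These operators agree on intersections of the weighted
spaces.

The right-moving mode with exponent \(a\) is
\[
 E[a]=e^{-ax}\Bigl(1,\ \frac1{\cc(a)},\
 \cc(a)\frac{\sin(a(z+1))}{\sin a}\Bigr).
\]
Define
\begin{align*}
 \ell_a(U)&=\frac12\int e^{ax}\bigl(\eta+\cc(a)q\bigr)\dd x,\\
 \Lambda_a(f)&=\frac12\int e^{ax}\Bigl(f_1+\cc(a)f_2+f_4\tan a
 -\int_{-1}^0\frac{\sin(a(z+1))}{\cos a}f_3\dd z\Bigr)\dd x.
\end{align*}
Multiplying the third equation of \eqref{eq:free} by \(e^{ax}\sin(a(z+1))\) and
integrating by parts gives, in the moving frame,
\begin{equation}
 \boxed{\frac{\mathrm d}{\mathrm dt}\ell_a(U)
 =a\bigl(\cc(a)-c\bigr)\ell_a(U)+\Lambda_a(\cL_0U).}
 \label{eq:amplitude}
\end{equation}
We also use this identity for complex \(a\) near \((0,\pi/2)\).  A term
\(\rho E[b]\) in the right tail of \(U\) contributes the pole \(\rho/(b-a)\) to
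\(\ell_a(U)\).

\subsection{The tail of a solitary wave}

\begin{lemma}[Two-term tail]
\label{lem:tail}
A solitary wave \(Q\) lies in \(H_b\) for \(|b|<\kappa\).  Put
\(E_1=E[\kappa]\).  There are a constant \(A\ne0\) and a function
\(E_2=e^{-2\kappa x}e_2(z)\), the latter depending only on \(c\), such that
\begin{align*}
 Q-AE_1&\in H_b &&(\kappa<b<2\kappa),\\
 Q-AE_1-A^2E_2&\in H_b &&(2\kappa<b<\min(3\kappa,\pi)).
\end{align*}
\end{lemma}

\begin{proof}
For \(\Re\zeta>0\), the inverse symbol of the steady operator \(\cL_0(0)\) is
meromorphic and polynomially bounded as \(|\Im\zeta|\to\infty\).  Its poles solve
\(\tan\zeta=c^2\zeta\).  They are real and simple, because \(\zeta^2\) is then an
eigenvalue of the positive Sturm--Liouville problem
\[
 -g''=\zeta^2g,\qquad g(-1)=0,\qquad c^2g'(0)=g(0).
\]
The first pole is \(\kappa\) and the second exceeds \(\pi\).

Since \(\cL_0(0)Q=O(Q^2)\), a shift of contour doubles any known decay exponent
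until a pole is met.  Starting from (S1), this gives \(Q\in H_b\) for
\(|b|<\kappa\), and then the first expansion.  As \(2\kappa\) is not a pole, the
equation \(\cL_0(0)E_2=-\frac12\cE''(0)[E_1,E_1]\) determines \(E_2\).  The
remaining source decays on the right with every exponent below \(3\kappa\), and
another shift gives the second expansion.

If \(A=0\), the doubling continues and \(Q=O(e^{-bx})\) for some \(b>\pi\).  But
the physical stream function is harmonic, zero on the bottom, and equal to
\(c\eta>0\) on the surface.  By the maximum principle it is bounded below by a
positive multiple of \(e^{-\pi x}\sin(\pi(y+1))\) for \(x>0\), \(-1<y<0\).  Hence
\(A\ne0\).
\end{proof}

It follows that \(V=\cL-\cL_0\), which contains no time derivative, maps
\(H_a\) into \(H_b\) whenever \(|a-b|<\kappa\).

\subsection{Linearization at a wave of any amplitude}

\begin{lemma}[Resolvent]
\label{lem:resolvent}
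Consider a solitary wave or its mirror image, with velocity \(c\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item On \(H_a\), the inverse \(R(\mu)=\cL(\mu)^{-1}\) is meromorphic for
\(\Re\mu>\Omega_c(a)\), with poles at the eigenvalues.  In each closed vertical
substrip it has finitely many poles and grows at most polynomially.
\item Eigenvalues, Jordan chains, and \(R(\mu)\) do not depend on \(a\) as long
as \(\Re\mu>\Omega_c(a)\).
\item For a spectrally stable wave and \(0<a<\kappa\), the linearized evolution
on \(H_a\) decays exponentially on the spectral complement of the eigenvalue
\(0\).
\end{enumerate}
\end{lemma}

\begin{proof}
The map \(x+\ii y\mapsto x+\ii y-(\varphi+\ii\Psi)/c\) sends the fluid domain of
the wave conformally onto \(S\) and changes \(x\) by a bounded amount.  The last
two linearized equations therefore determine the stream function boundedly on
\(H_a\), as they do at rest.

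Let \(h\) be the surface value of this map, \((\mathsf u,\mathsf v)\) the
surface velocity, and \(\beta=c-\mathsf u\).  By (S1), \(\beta\) does not
vanish.  For a perturbation \((\eta,q)\) set
\(p=q-\partial_x(\mathsf v\eta)\).  After elimination of the stream function,
\(\cL U=f\) becomes \cite[Sections~2 and 4]{PS}
\begin{equation}
\begin{gathered}
 \eta_t=\partial_x(\beta\eta)-\cK p+\tilde f_1,\qquad
 p_t=\partial_x(\beta p-\tg\eta)+\tilde f_2,\\
 \cK p(x)=-\,\mathrm{p.v.}\!\int
 \frac{h'(x)p(x')\dd x'}{2\sinh\frac\pi2(h(x)-h(x'))},
\end{gathered}
\label{eq:surface}
\end{equation}
where \(f\mapsto\tilde f\) is bounded on \(H_a\).  Put \(D=-\ii\partial_x\).
After conjugation by \(e^{ax}\), the operator \(\cK-\ii\tanh D\) has a smooth
kernel that decays exponentially in both variables.

Set \(\Xi=(e^{ax}\eta,\langle D\rangle^{-1/2}e^{ax}p)\) and
\(J=\partial_x\langle D\rangle^{-1/2}\).  Modulo operators of order \(-1/2\), the
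generator of \eqref{eq:surface} in these variables is
\[
 \cA=\beta\partial_x-a\beta+
 \begin{pmatrix}\beta'&-J\\-J\tg&\beta'/2\end{pmatrix}.
\]
It is elliptic of order one.  If \(\cA_0\) is the generator at rest, then
\(\mu-\cA\) differs from \((\beta/c)(\mu-\cA_0)\) by a compact operator
\(H^1\to L^2\).  So it is Fredholm of index zero for \(\Re\mu>\Omega_c(a)\).

For large frequencies define
\[
 m=\Bigl(\frac{|\beta|}{\tg}\Bigr)^{1/2}
 \exp\Bigl(2a\int_0^x\bigl(c/\beta-1\bigr)\Bigr),\qquad
 n=\frac{m\beta}2\Bigl(\log\frac{|\beta|}{\tg}\Bigr)'.
\]
The function \(m\) is bounded above and below.  Put
\[
 M=\int m\bigl(\tg|\Xi_1|^2+|\Xi_2|^2\bigr),\qquad
 M_1=-\Re\int n\,\overline{\Xi_1}\,\partial_x\langle D\rangle^{-3/2}\Xi_2.
\]
Along \(\Xi_t=\cA\Xi\), and modulo \(O(\|\Xi\|_{L^2}\|\Xi\|_{H^{-1/2}})\),
integration by parts gives
\[
 \dot M=-2acM+\int n\bigl(\tg|\Xi_1|^2-|\Xi_2|^2\bigr),\qquad
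 \dot M_1=-\int n\bigl(\tg|\Xi_1|^2-|\Xi_2|^2\bigr).
\]
Apply the sum of these identities of quadratic forms to
\((\mu-\cA)\Xi=F\).  In a closed substrip \(\Re\mu+ac\) has a positive lower
bound, so
\[
 \|\Xi\|_{L^2}\lesssim\|\Xi\|_{H^{-1/2}}+\|F\|_{L^2}.
\]
The equation also gives
\(|\mu|\|\Xi\|_{H^{-1}}\lesssim\|\Xi\|_{L^2}+\|F\|_{L^2}\).  By interpolation,
\(\|\Xi\|_{L^2}\lesssim\|F\|_{L^2}\) for large \(|\Im\mu|\).  Ellipticity and the
analytic Fredholm theorem now prove (i).

If \(\cL(\mu)Y=f\), then \(Y=R_0(\mu)(f-VY)\).  This changes the weight by any
step smaller than \(\kappa\), and iteration proves (ii).

The estimate for \(\dot M\) and the Fredholm property show that \(\cA\) generates
a semigroup on \(L^2\).  In (iii) we have \(\Omega_c(a)<0\), and the resolvent
on the spectral complement is uniformly bounded for \(\Re\mu\ge0\).  The
Gearhart--Pr\"uss theorem \cite{Pr} gives exponential decay in \(L^2\), and
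hence on the domain \(H^k\) of \(\cA^k\).
\end{proof}

By (ii), we may speak of eigenvalues with \(\Re\mu>0\) without naming the
weight.

\section{A necessary condition for elastic collision}
\label{sec:criterion}

Put \(\kappa=\kappa_1\le\kappa_2\), \(\sigma=c_1+c_2\), and
\(\lambda=\kappa\sigma\).  We use the coordinate \(\theta=x+c_2t\) of the second
wave, with weights \(e^{a\theta}\).  In this section and the next, \(Q_1\) and
\(Q_2\) stand for \(Q_1(\theta-\sigma t)\) and \(\check Q_2(\theta)\), and
\(\cL\) is the linearization at the latter.  For \(a\ge0\) the free growth rate
is
\[
 \Omega(a)=a\bigl(\cc(a)+c_2\bigr).
\]
Thus \(\Omega(a)<a\sigma\) for \(0<a<\kappa\), \(\Omega(\kappa)=\lambda\), and
\(\Omega(\kappa_*)=2\lambda\).

\subsection{Definition of the coefficient}

With \(\tau=Ae^{\lambda t}\), the tail of \(Q_1\) is
\(\tau E_1(\theta)+\tau^2E_2(\theta)+\cdots\).  We look for a formal solution
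\[
 Q_2+\tau(E_1+Y_1)+\tau^2(E_2+Y_2)+\cdots.
\]
Write
\[
 \Phi_2(P,v)=\tfrac12\cE''(Q_2)[P+v,P+v]-\tfrac12\cE''(0)[P,P]
 =O(Q_2P^2)+O(Pv)+O(v^2).
\]
The equations at orders \(\tau\) and \(\tau^2\) are
\begin{equation}
 \cL(\lambda)Y_1=-VE_1,\qquad
 \cL(2\lambda)Y_2=F:=-VE_2-\Phi_2(E_1,Y_1).
 \label{eq:Y}
\end{equation}
Suppose that \(\lambda\) and \(2\lambda\) are not eigenvalues of \(Q_2\).  Since
\(VE_1\in H_a\) for \(0<a<2\kappa\), Lemma~\ref{lem:resolvent} gives
\(Y_1\in H_a\) for \(0<a<\kappa\).  Then \(F\in H_a\) for \(\kappa<a<2\kappa\), and
\(Y_2\in H_a\) for \(\kappa<a<\kappa_*\).  Finally,
\(\cL_0(2\lambda)Y_2=F-VY_2\) lies in \(H_a\) for \(\kappa<a<2\kappa\).  Define
\begin{equation}
 \boxed{W(Q_2,c_1)=\frac{\Lambda_{\kappa_*}(F-VY_2)}{\Omega'(\kappa_*)}.}
 \label{eq:W}
\end{equation}
By \eqref{eq:amplitude}, the singular part of \(\ell_a(Y_2)\) at \(\kappa_*\) is
\(W/(\kappa_*-a)\).  The slower wave enters \(W\) only through its speed.

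\begin{theorem}[Second-harmonic criterion]
\label{thm:criterion}
Let \(Q_1,Q_2\) be any solitary waves with \(c_1\le c_2\).  Suppose that
\(2\lambda\) is not an eigenvalue of \(Q_2\), and that \(Q_2\) has no eigenvalue
with real part \(\lambda\).  If the waves have a tight elastic head-on
collision, then \(W(Q_2,c_1)=0\).
\end{theorem}

\subsection{Decay classes}

Write \(f\in\cl ar\) if \(\|\partial_t^jf(t)\|_{k,a}=O(e^{\mu t})\) on \(t\le0\)
for all \(j,k\) and all \(\mu<r\sigma\).  We call \(a\) the weight and \(r\) the
rate.  Both add under multiplication, and multiplication by \(\tau E_1\) adds
\(\kappa\) to each.  Lemma~\ref{lem:tail} gives
\begin{equation}
\begin{aligned}
 Q_2\in\cl b0,\quad Q_1&\in\cl bb&&(|b|<\kappa),\\
 Q_1-\tau E_1&\in\cl bb&&(\kappa<b<2\kappa),\\
 Q_1-\tau E_1-\tau^2E_2&\in\cl bb&&(2\kappa<b<\min(3\kappa,\pi)).
\end{aligned}
\label{eq:classes}
\end{equation}

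\begin{lemma}[Changing the weight and the rate]
\label{lem:shift}
Let \(0\le a_0,a<\pi/2\), and let \(v\in\cl{a_0}{r_0}\) with
\(\Omega(a_0)<r_0\sigma\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item If \(\cL_0v\in\cl ar\) and \(\Omega(a)<r\sigma\), then \(v\in\cl ar\).
\item If \(\cL v\in\cl{a_0}r\) and no eigenvalue satisfies
\(r_0\sigma\le\Re\mu<r\sigma\), then \(v\in\cl{a_0}r\).
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:group}, Duhamel's formula from \(t=-\infty\) holds in
\(H_{a_0}\).  In case (i) its integral also converges in \(H_a\), with the stated
rate.  For (ii), multiply \(v\) by a cutoff equal to one for \(t\le-1\) and zero
near \(t=0\).  Take the Laplace transform in time on a line just to the left of
\(\Re\mu=r_0\sigma\).  Lemma~\ref{lem:resolvent}(i) allows the inversion contour
to be moved to any line to the left of \(\Re\mu=r\sigma\).
\end{proof}

Let \(U\) be an elastic collision.  Translate \(x\) and \(t\) so that
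\(x_1^-=x_2^-=0\), and put \(v=U-Q_1-Q_2\).  The equations and elliptic
regularity bound all time derivatives of \(U\) in \(H_0\).  By interpolation,
tightness therefore gives \(v\in\cl0\kappa\).

\begin{lemma}[Decay behind the incoming waves]
\label{lem:exterior}
If \(v\in\cl0\gamma\) with \(0<\gamma\le\kappa\), then \(v\in\cl a\gamma\) for
\(0\le a<\gamma\).
\end{lemma}

\begin{proof}
We have
\begin{equation}
 \cL_0v=O(Q_1Q_2)+O(Q_1v)+O(Q_2v)+O(v^2).
 \label{eq:vfree}
\end{equation}
By \eqref{eq:classes}, the first three terms lie in \(\cl a\gamma\).  Choose
\(\Omega(a)<\mu<\gamma\sigma\), and for \(M\ge1\) set
\[
 N_M=\sup_{t\le0}e^{-\mu t}\bigl\|\min(M,e^{a\theta})v(t)\bigr\|_{L^2}<\infty.
\]
Split the source smoothly where \(e^{a\theta}=M\).  Apply \eqref{eq:group} in
\(H_a\) to the left part and in \(H_0\) to the right part.  This gives the Duhamel
estimate for the truncated weight, with a constant independent of \(M\).

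Outside a compact subset of space-time, any fixed local Sobolev norm of \(v\) is
as small as we wish.  Hence \eqref{eq:quad} gives \(N_M\le C+\frac12N_M\).  Let
\(M\to\infty\).  Interpolation with \(v\in\cl0\gamma\) then controls all
derivatives in every smaller weight.
\end{proof}

These two lemmas also hold with the waves interchanged by reflection, since
\(\Omega(a)\) is then replaced by \(a(\cc(a)+c_1)\le\Omega(a)\).  By time
reversal they hold as \(t\to+\infty\).

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Lemma~\ref{lem:exterior},
\begin{equation}
 v\in\cl a\kappa\qquad(0\le a<\kappa).
 \label{eq:vclass}
\end{equation}
Thus \(B(a)=\ell_a(U(0))\) is holomorphic near \((0,\kappa)\).  We continue it
along the real axis to \(\kappa_*\) in two ways.  Let
\(\mathcal J=(0,\min(2\kappa,\pi/2))\).

Apply \eqref{eq:amplitude} to \(Q_1\), \(Q_2\), and \(\tau Y_1\).  The sources are
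\(O(Q_1^2)\), \(O(Q_2^2)\), and \(-\tau V(E_1+Y_1)\).  All lie in \(H_a\) for
\(a\in\mathcal J\).  The corresponding divisors are \(a\sigma-\Omega(a)\),
\(-\Omega(a)\), and \(\lambda-\Omega(a)\).  Consequently
\begin{equation}
 \ell_a(Q_1),\ \ell_a(Q_2),\ \ell_a(Y_1)
 \text{ are meromorphic near }\mathcal J,
 \text{ with poles at most at }\kappa.
 \label{eq:regular}
\end{equation}

\emph{Step 1: the outgoing waves give no pole at \(\kappa_*\).}
In this step we use the laboratory frame.  Let \(Q_1^+\) be the outgoing
right-moving wave and put \(U^+=U-Q_1^+\).  Lemma~\ref{lem:exterior}, applied as
\(t\to+\infty\) in the frame of \(Q_1^+\), controls the error in
\eqref{eq:elastic}.  For \(0<b<\kappa\), \(\delta>0\), and \(t\ge0\) we obtain
\[
 \|U^+(t)\|_{k,b}\lesssim e^{(\delta-bc_2)t},\qquad
 \|Q_1^+(t)\|_{k,b}\lesssim e^{bc_1t}.
\]
Now \(\cL_0U^+=O(Q_1^+U^+)+O((U^+)^2)\).  Taking \(b=a/2\) and using
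\(c_1\le c_2\), this source is \(O(e^{\delta t})\) in \(H_a\) for all
\(a\in\mathcal J\) and \(\delta>0\).  For \(0<a<\kappa\), \eqref{eq:amplitude}
gives
\[
 \ell_a(U^+(0))=-\int_0^\infty e^{-a\cc(a)t}\Lambda_a(\cL_0U^+)\dd t.
\]
The integral is holomorphic near all of \(\mathcal J\).  By \eqref{eq:regular},
\(B\) continues meromorphically and is regular at \(\kappa_*\).

\emph{Step 2: the incoming solution to first order.}
Put \(w=v-\tau Y_1\).  Taylor expansion of
\(\cE(Q_2+Q_1+v)-\cE(Q_2)-\cE(Q_1)=0\) gives
\begin{equation}
 \cL w=-V(Q_1-\tau E_1)-\Phi_2(Q_1,v)-\Phi_3,
 \label{eq:w}
\end{equation}
where \(\Phi_3=O(Q_2Q_1^3)+O(Q_1^2v)+O(Q_1v^2)+O(v^3)\).  For \(0<a<\kappa\),
\eqref{eq:classes} and \eqref{eq:vclass} put the right side in
\(\cl a{\kappa+a}\).  Also \(w\in\cl a\kappa\), and a strip around
\(\Re\mu=\lambda\) contains no eigenvalue.  Lemma~\ref{lem:shift}(ii) yields
\begin{equation}
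 w\in\cl a{\kappa+\delta_a}\quad\text{for some }\delta_a>0
 \qquad(0<a<\kappa).
 \label{eq:wclass}
\end{equation}

\emph{Step 3: the second-order source.}
Write \eqref{eq:w} as \(\cL w=\tau^2F+G\).  We claim that \(G\) has rate greater
than \(2\kappa\) in every weight \(a\in(\kappa,2\kappa)\).  Its terms are of four
kinds.
\begin{itemize}
\item There are products of \(Q_2\) with one of
\[
 Q_1-\tau E_1-\tau^2E_2,\quad (Q_1-\tau E_1)Q_1,\quad
 (Q_1-\tau E_1)\tau E_1,\quad Q_1^3.
\]
These four functions lie in \(\cl bb\) for \(b\) slightly above \(2\kappa\).
Since \(b-a<\kappa\), the factor \(Q_2\) converts the weight to \(a\).
\item The product \((Q_1-\tau E_1)\tau Y_1\) has rate \(\kappa+b\) for any
\(b\in(\kappa,a)\).
\item There are products of \(w\) with \(Q_1\), \(v\), or \(\tau Y_1\).  Give the
second factor a weight close to \(\kappa\) and use \eqref{eq:wclass}.
\item The terms \(Q_1^2v\), \(Q_1v^2\), and \(v^3\) have rate at least
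\(\kappa+a\).
\end{itemize}
This proves the claim.

Fix a small \(\delta>0\), and choose \(b\in(\kappa,\kappa_*)\) so close to
\(\kappa\) that \(\Omega(b)<(\kappa+\delta)\sigma\).  By \eqref{eq:wclass} with
weight \(\kappa/2\),
\[
 \cL_0w=\tau^2F+G-Vw\in\cl b{\kappa+\delta}.
\]
Lemma~\ref{lem:shift}(i) gives \(w\in\cl b{\kappa+\delta}\).

\emph{Step 4: the incoming waves give a pole.}
Let \(\widehat w(\mu)=\int e^{-\mu t}\chi(t)w(t)\dd t\), where \(\chi\) is the
cutoff from Lemma~\ref{lem:shift}.  In \(H_b\),
\[
 \cL(\mu)\widehat w(\mu)=\frac{A^2F}{2\lambda-\mu}+\widehat G(\mu),
\]
with \(\widehat G\) holomorphic for \(\Re\mu<2\lambda+\delta'\) and some
\(\delta'>0\).  So \(\widehat w\) continues meromorphically to
\(\Omega(b)<\Re\mu<2\lambda+\delta'\).  Its singular part at \(2\lambda\) is
\(A^2Y_2/(2\lambda-\mu)\).

The function \(\ell_a(w(0))\) is holomorphic near \((0,b)\).  For
\(\kappa<a<b\), \eqref{eq:amplitude} gives
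\[
 \ell_a(w(0))=\int_{-\infty}^0e^{-\Omega(a)t}
 \Lambda_a\bigl(\tau^2F+G-Vw\bigr)\dd t.
\]
Up to a function holomorphic near \((\kappa,\kappa_*]\), this equals
\[
 \frac{A^2\Lambda_a(F)}{2\lambda-\Omega(a)}
 -\Lambda_a\bigl(V\widehat w(\Omega(a))\bigr).
\]
This expression is meromorphic there, because \(V\) maps \(H_b\) into \(H_a\).
Its singular part at \(\kappa_*\) is \(A^2W/(\kappa_*-a)\).  By
\eqref{eq:regular}, \(B\) has the same singular part.  Step~1 and \(A\ne0\) force
\(W=0\).
\end{proof}

\section{The coefficient in the long-wave limit}
\label{sec:small}

\begin{theorem}[Small-amplitude value]
\label{thm:small}
For waves of the small-amplitude family with
\(\kappa_1\le\kappa_2\le K\kappa_1\),
\begin{equation}
 \boxed{W(Q_2,c_1)=-3\kappa_1\kappa_2+O_K(\kappa_1^{5/2}).}
 \label{eq:Wsmall}
\end{equation}
\end{theorem}

Put \(\eps=\kappa\), so that \(\kappa_*=2\eps+O(\eps^3)\).  Constants in this
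section depend on \(K\) but not on \(\eps\), and only finitely many derivatives
are used.  For \(n=1,2\) let \(a_\pm=(n\pm\frac1{100})\eps\).  Write
\(f=O_n(\varrho)\) if
\[
 \|f\|_{k,a_-}+\|f\|_{k,a_+}\lesssim\varrho\,\eps^{-1/2}.
\]
Let \(\chi\) be a fixed smooth function of \(\eps\theta\), zero for
\(\eps\theta\le0\) and one for \(\eps\theta\ge1\).  Set \(k_1=\kappa\) and
\(k_2=\kappa_*\).

\begin{lemma}[Uniform solvability]
\label{lem:uniform}
If \(f=O_n(\varrho)\), the solution \(Y\in H_{a_-}\) of \(\cL(n\lambda)Y=f\) has
the form
\[
 Y=\rho\chi E[k_n]+O_n(\varrho/\eps),\qquad |\rho|\lesssim\varrho/\eps.
\]
\end{lemma}

\begin{proof}
We have \(n\lambda-\Omega(a_-)\gtrsim\eps\).  In the variables \(\Xi\) with weight
\(a_-\), the free resolvent therefore has norm \(O(\eps^{-1})\) from \(L^2\) to
\(H^1\).  By (S3) and \eqref{eq:surface}, \(\cA-\cA_0\) has norm \(O(\eps^2)\)
from \(H^1\) to \(L^2\).  A Neumann series and ellipticity give
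\(R(n\lambda)=O(\eps^{-1})\) on \(H_{a_-}\).  Hence
\(\cL_0(n\lambda)Y=f-VY=O_n(\varrho)\).

Now move the spatial contour from \(\Re\zeta=a_-\) to \(\Re\zeta=a_+\).  The two
divisors are \(n\lambda-c_2\zeta+\zeta\cc(\zeta)\) and \(n\lambda-\Omega(\zeta)\).
The first has real part \(\gtrsim\eps\) by \eqref{eq:symbol}.  For the second,
\(\Omega'\ge1\) on the imaginary axis and \(\Omega''\) is bounded near that axis.
Thus \(\Re\Omega'\ge\frac12\) in the strip, and
\(|n\lambda-\Omega(\zeta)|\ge\frac12|\zeta-k_n|\).  We cross only the simple pole
\(k_n\).  Its coefficient is
\(\rho=\Lambda_{k_n}(f-VY)/\Omega'(k_n)=O(\varrho/\eps)\), and
\(\|Y-\rho E[k_n]\|_{k,a_+}\lesssim\varrho\eps^{-3/2}\).
\end{proof}

The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Approximate harmonics]
\label{lem:approx}
There are functions \(Z_1,Z_2\) and constants
\[
 \cT=1+O(\eps^2),\qquad
 W_0=-\frac94\,\eps\int\eta_2\dd x+O(\eps^4),
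\]
where \(\eta_2\) is the elevation of \(Q_2\), with the following properties.
Far to the left, \((Z_1,Z_2)=(E_1,E_2)\).  Far to the right,
\((Z_1,Z_2)=(\cT E_1,\ \cT^2E_2+W_0E[\kappa_*])\).  The functions
\(e^{\kappa\theta}Z_1\) and \(\eps^2e^{2\kappa\theta}E_2\) are uniformly bounded
with their derivatives, and
\[
 \cL(\lambda)Z_1=O_1(\eps^{11/2}),\qquad
 \cL(2\lambda)Z_2+\tfrac12\cE''(Q_2)[Z_1,Z_1]=O_2(\eps^{7/2}).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Lemma~\ref{lem:uniform} with \(n=1\) gives
\[
 E_1+Y_1=Z_1+\rho_1\chi E_1+O_1(\eps^{9/2}),\qquad\rho_1=O(\eps^{9/2}).
\]
Put \(\widetilde Z_2=Z_2+(2\cT\rho_1+\rho_1^2)\chi E_2\).  The added term cancels
the change in the quadratic source at \(+\infty\).  It has size
\(\eps^{5/2}e^{-2\kappa\theta}\).  Derivatives of \(\chi\) gain a factor \(\eps\),
and \(V\) gains \(\eps^2\).  Therefore
\[
 \cL(2\lambda)\widetilde Z_2+\tfrac12\cE''(Q_2)[E_1+Y_1,E_1+Y_1]
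 =O_2(\eps^{7/2}).
\]
Lemma~\ref{lem:uniform} with \(n=2\) gives
\[
 E_2+Y_2=\widetilde Z_2+\rho_2\chi E[\kappa_*]+O_2(\eps^{5/2}),
 \qquad\rho_2=O(\eps^{5/2}).
\]
Reading off the pole of \(\ell_a(Y_2)\) at \(\kappa_*\), we get \(W=W_0+\rho_2\).
The mass formula in (S3) completes the proof.
\end{proof}

\section{Continuation to large amplitude}
\label{sec:branch}

\begin{theorem}[Cancellation is exceptional]
\label{thm:generic}
Outside a set of parameters \(s\) with no accumulation point in \((0,\infty)\),
the function \(c_1\mapsto W(Q_s,c_1)\) is meromorphic and not identically zero on
\((1,c_s]\), and \(W(Q_s,c_s)\) is defined and nonzero.
\end{theorem}

\begin{proof}
We first strengthen the analyticity in (S2).  Fix \(s_0\) and
\(0<b<\kappa(c_{s_0})\).  The steady problem in \cite{CWW} is an elliptic
boundary-value problem on a strip.  Its limiting operator at infinity has no
exponent in \([-b,b]\), as computed in Lemma~\ref{lem:tail}.  Its linearization is
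therefore Fredholm of index zero, with the same kernel, on the unweighted space
and on every smoother H\"older space with weight \(\cosh(bx)\).

Perform the Lyapunov--Schmidt reduction in both spaces with the same finite-rank
projections.  The reductions agree by uniqueness in the implicit function
theorem.  Nearby waves are thus the values of an analytic map into the weighted
space.  Its arguments are \(c\) and the kernel coordinates, which are analytic
along the curve.  So, after local reparametrization, \(s\mapsto Q_s\) is analytic
in any fixed Sobolev norm with weight below \(\kappa(c_{s_0})\).

Fix also \(c_1^0\in(1,c_{s_0}]\).  The construction of \(W\) at this point uses
finitely many derivatives and finitely many weights, subject to strict
inequalities.  The same choices work for nearby \((s,c_1)\), including when
\(c_1^0=c_{s_0}\).  The sources and the elimination of the stream function are
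analytic in these parameters.  So is the Fredholm family \(\mu-\cA\).  Its inverse
is locally an analytic operator divided by a finite determinant, which vanishes
exactly at the eigenvalues.  Hence, locally,
\[
 W(Q_s,c_1)=\mathsf N(s,c_1)/\mathsf D(s,c_1),
\]
with \(\mathsf N,\mathsf D\) analytic, and \(\mathsf D=0\) exactly when \(\lambda\)
or \(2\lambda\) is an eigenvalue.  For fixed \(s\) the eigenvalues are isolated,
and \(\lambda\) is strictly increasing in \(c_1\).  Thus \(W(Q_s,\cdot)\) is
meromorphic.

Consider in turn the three conditions
\[
 \mathsf N(s,\cdot)\equiv0,\qquad \mathsf D(s,c_s)=0,\qquad \mathsf N(s,c_s)=0.
\]
Near any \(s_0\), each holds either for finitely many \(s\) or for all \(s\).  The
accumulation points of each condition therefore form an open and closed subset of
\((0,\infty)\).  By (S3) and Theorem~\ref{thm:small}, all three conditions fail for
small \(s\).  So there are no accumulation points.
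\end{proof}

\section{Elastic collisions of stable waves are tight}
\label{sec:tight}

\begin{theorem}[Automatic convergence rate]
\label{thm:tight}
Every elastic head-on collision of two spectrally stable solitary waves is tight.
\end{theorem}

By time reversal it suffices to consider \(t\to-\infty\).  The waves are then
centered at \(x_1=c_1t\) and \(x_2=-c_2t\).  Constants may depend on the solution.

\subsection{Decay between the waves}

Let \(P=\varphi_t\).  This function is harmonic, satisfies \(P_y=0\) on the bottom,
and equals \(-\eta-\frac12|\nabla\Psi|^2\) on the surface.  The energy density and
flux
\[
 e=\frac{\eta^2}2+\frac12\int_{-1}^\eta|\nabla\Psi|^2\dd y,\qquad
 j=-\int_{-1}^\eta P\,\Psi_y\dd y
\]
satisfy \(e_t+j_x=0\).  Write \(\cH=\int e\dd x\).  By \eqref{eq:elastic},
\(\cH(U)=\cH(Q_1)+\cH(Q_2)\).

\begin{lemma}[Localization of energy]
\label{lem:middle}
There is \(\alpha>0\) such that, for all sufficiently negative \(t\) and
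\(x_1\le x\le x_2\), every local Sobolev norm of \(U(t)\) near \(x\) is
\(O(e^{-\alpha d/2})\), where \(d=\min(x-x_1,x_2-x)\).  The energy in \(\{x<0\}\)
converges exponentially to \(\cH(Q_1)\).
\end{lemma}

\begin{proof}
Fix \(c_0\in(1,c_1)\) and let \(m=\operatorname{sech}^2(\alpha(x-x_0))\).  We claim
that, for small \(\alpha\) and very negative \(t\), uniformly in \(x_0\),
\begin{equation}
 \Bigl|\int mj\dd x\Bigr|\le c_0\int me\dd x+C\bigl(m(x_1)+m(x_2)\bigr).
 \label{eq:flux}
\end{equation}
In flattened coordinates, \(\Delta P=O(\eta P)\) and \(P^0=-\eta+O(\Psi^2)\).  The
flat Poisson kernel with Neumann bottom is positive, has mass one, and decays
exponentially.  Jensen's inequality gives
\[
 \|\sqrt m\,P\|_{L^2(S)}\le(1+C\alpha)\|\sqrt m\,P^0\|_{L^2}
 +C\|\sqrt m\,\Delta P\|_{L^2(S)}.
\]
Outside large fixed neighborhoods of \(x_1,x_2\), the local norms of \((U,P)\) are
arbitrarily small.  There \eqref{eq:quad} and Poincar\'e's inequality bound the
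quadratic terms by a small multiple of \(\|\sqrt m\,P\|+(\int me)^{1/2}\).  The two
neighborhoods contribute at most \(C(m(x_1)+m(x_2))^{1/2}\).  Absorb the term
containing \(P\) and apply Cauchy--Schwarz to \(j\).  This proves \eqref{eq:flux}.

Put \(I(t,x_0)=\frac12\int(1-\tanh(\alpha(x-x_0)))\,e\dd x\).  If \(x_0\) moves
with velocity \(c_0\), then
\[
 \frac{\mathrm dI}{\mathrm dt}=\frac\alpha2\int m(c_0e-j)\dd x
 \ge-C\bigl(m(x_1)+m(x_2)\bigr).
\]
Followed backward from a point between the waves, this line separates linearly from
both, and \(I\to\cH(Q_1)\).  Hence \(I\ge\cH(Q_1)-Ce^{-2\alpha d}\).  The mirror
argument gives \(\cH(U)-I\ge\cH(Q_2)-Ce^{-2\alpha d}\).  Together,
\[
 |I(t,x_0)-\cH(Q_1)|\le Ce^{-2\alpha d}.
\]
The difference \(I(t,x_0+1)-I(t,x_0)\) controls the energy near \(x_0\).
Interpolation and \(\cE_4=0\) give the first assertion.  Taking \(x_0=0\) gives the
second.
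\end{proof}

\subsection{Proof of the convergence rate}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
\emph{Step 1: modulation.}
Let \(U_1\) be \(U\) multiplied by a cutoff equal to one for \(x\le0\) and zero for
\(x\ge1\).  We work in the frame of \(Q_1\).  By Lemma~\ref{lem:middle}, there are
small \(a,\gamma>0\), with \(2a<\kappa\), such that \(U_1\to Q_1\) and
\(\cE(U_1)=O(e^{\gamma t})\) in both \(H_0\) and \(H_{2a}\).

Let \(\cA\) now denote the linearized generator at \(Q_1\) in the surface variables
\((\eta,q)\), and let a subscript \(\mathrm s\) select these components.  The
spectral projection at zero is
\[
 \Pi f=\pi_1(f)\,\partial_xQ_{1,\mathrm s}+\pi_2(f)\,Q^\sharp,
 \qquad\cA Q^\sharp=-\partial_xQ_{1,\mathrm s}.
\]
By Lemma~\ref{lem:resolvent}(ii), \(\pi_1\) and \(\pi_2\) are continuous on \(H_a\) and
on \(H_{2a}\).  The implicit function theorem gives \(\xi(t)\to0\) such that
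\(u=U_1(t,\cdot+\xi(t))-Q_1\) satisfies \(\pi_1(u_{\mathrm s})=0\).  Eliminating the
stream function as in Lemma~\ref{lem:resolvent}, we obtain
\begin{equation}
 \partial_tu_{\mathrm s}=\cA u_{\mathrm s}
 +\dot\xi\,\partial_x(Q_{1,\mathrm s}+u_{\mathrm s})+\tilde f,
 \label{eq:mod}
\end{equation}
where \(\tilde f\) is a bounded linear image of \(O(u^2)+\cE(U_1)\).

Put \(\rho=\pi_2(u_{\mathrm s})\) and \(N=\|u\|_{k,a}\), with \(k\) large and fixed.
Apply \(\pi_1\) and \(\pi_2\) to \eqref{eq:mod}, estimating \(\tilde f\) in \(H_{2a}\).
This gives
\begin{equation}
 \dot\xi=\rho+O(N^2+e^{\gamma t}),\qquad\dot\rho=O(N^2+e^{\gamma t}).
 \label{eq:ode}
\end{equation}
By \eqref{eq:quad}, every norm of \(\dot\xi\,\partial_xu_{\mathrm s}+\tilde f\) in
\(H_a\) is \(o(1)N+O(e^{\gamma t})\).  The same holds for the nonlinear part of the
stream function.  Let a bar denote the supremum of the absolute value over
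\((-\infty,t]\).  Duhamel's formula for \((1-\Pi)u_{\mathrm s}\) and
Lemma~\ref{lem:resolvent}(iii) give
\(\bar N\lesssim\bar\rho+o(1)\bar N+e^{\gamma t}\).  Hence
\begin{equation}
 \bar N\lesssim\bar\rho+e^{\gamma t}.
 \label{eq:Nbar}
\end{equation}

\emph{Step 2: exponential convergence.}
Suppose that \(|\rho(t)|=\bar\rho(t)\ge C_0e^{\gamma t}\) at some very negative time,
with \(C_0\) large.  By \eqref{eq:ode} and \eqref{eq:Nbar}, there is a fixed
\(\delta>0\) such that \(\rho\) varies by at most \(\bar\rho(t)/2\) on
\([t-\delta/\bar\rho(t),t]\).  Then \(\xi\) changes by at least \(\delta/4\) on this
interval.  This contradicts \(\xi\to0\).  Since \(\rho\to0\), each supremum
\(\bar\rho(t)\) is attained.  It follows that \(\bar\rho\), \(N\), and \(\xi\) are
\(O(e^{\gamma t})\).

The density of \(\cH(Q_1+u)-\cH(Q_1)-\cH(u)\) is \(O(Q_1u)\), so its integral is
\(O(N)\).  By Lemma~\ref{lem:middle}, \(\cH(Q_1+u)-\cH(Q_1)\) decays exponentially.
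Hence so does \(\cH(u)\).  By interpolation and the equation for \(q\), \(u\) decays
exponentially in \(H_0\).  The same argument applies to the second wave.  In the
notation of Section~\ref{sec:criterion}, we have \(v\in\cl0\gamma\) for some new
\(\gamma>0\).

\emph{Step 3: the rate of overlap.}
Suppose \(\gamma<\kappa\), and put \(\gamma'=\min(\kappa,3\gamma/2)\).
Lemma~\ref{lem:exterior} gives \(v\in\cl{\gamma/2}\gamma\).  Therefore
\[
 \cL v=O(Q_1Q_2)+O(Q_1v)+O(v^2)\in\cl{\gamma/2}{\gamma'}.
\]
By stability and Lemma~\ref{lem:shift}(ii), \(v\in\cl{\gamma/2}{\gamma'}\), so
\(O(Q_2v)\in\cl0{\gamma'}\).  Interchanging the waves gives
\(O(Q_1v)\in\cl0{\gamma'}\).  Now \eqref{eq:vfree} and Lemma~\ref{lem:shift}(i) give
\(v\in\cl0{\gamma'}\).  After finitely many repetitions, \(v\in\cl0\kappa\).
\end{proof}

\subsection{Proof of the main collision theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
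Let \(\mathcal D\) be the exceptional set in Theorem~\ref{thm:generic}.  For
\(s\notin\mathcal D\), let \(\Sigma_s\) consist of the zeros of \(W(Q_s,\cdot)\) and the
speeds for which the eigenvalue hypothesis of Theorem~\ref{thm:criterion} fails.  By
meromorphy and Lemma~\ref{lem:resolvent}(i), \(\Sigma_s\) is finite in every compact
subset of \((1,c_s]\).  Theorem~\ref{thm:criterion} gives (i), and
Theorem~\ref{thm:tight} then gives (ii).

For stable waves the eigenvalue hypothesis always holds.  Thus (iii) follows from
\(W(Q_s,c_s)\ne0\).  Reflection at a wall is the case of a mirror-symmetric solution.
Part (iv) follows in the same way from (S3) and \eqref{eq:Wsmall}.
\end{proof}

\section{Discussion and conclusion}

The condition \(W=0\) resembles the Zakharov--Schulman condition, with a solitary wave
of finite amplitude in place of still water and exponential tails in place of plane
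waves.  It constrains actual solutions, because the pole at \(\kappa_*\) is fixed before
the collision and cannot be removed during it.  The long-wave limit serves only to show
that an analytic function is not identically zero.

Several questions are left open.  We have not shown that the exceptional sets are empty
at large amplitude.  For unstable waves we exclude only tight collisions, and not slower
convergence along stable or unstable manifolds.  The argument gives no lower bound on
radiated energy, and it does not assert that a colliding solution stays smooth or remains
a graph.  Nor does it cover the Dysthe solitons of \cite{FD}, whose mean flow decays only
algebraically.

\appendix
\section{Derivation of the long-wave harmonics}
\label{app}

We prove Lemma~\ref{lem:approx}.  Put \(\nu=\eps^2\).  We consider states with
\(\eta,q=O(\nu)\) on which each \(x\)-derivative gains a factor \(\eps\).  Errors are
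measured relative to \(\nu\).  The function
\[
 \Psi=(y+1)\varpi-\frac{(y+1)^3}6\varpi_{xx}+\frac{(y+1)^5}{120}\varpi_{xxxx},
 \qquad
 \varpi=q+\frac12\bigl((1+\eta)^2q_x\bigr)_x+\frac5{24}q_{xxxx},
\]
satisfies \(\cE_3=\cE_4=0\) with relative error \(O(\nu^3)\).  To the same accuracy, the
other two equations become
\begin{equation}
\begin{aligned}
 \eta_t+\partial_x\bigl[(1+\eta)q+\tfrac13q_{xx}+(\eta q_x)_x
 +\tfrac2{15}q_{xxxx}\bigr]&=0,\\
 q_t+\partial_x\bigl[\eta+\tfrac12q^2-\tfrac12q_x^2\bigr]&=0.
\end{aligned}
\label{eq:model}
\end{equation}
By Taylor's formula at the bottom, \(Q_2\) and the tail \(\tau E_1+\tau^2E_2\) have this
form and solve \eqref{eq:model} to that accuracy.  For the tail, and everywhere below, we
compute modulo \(\tau^3\).

Set \(X=\eps x\), \(T=\eps t\), and \((\eta,q)=\nu(r+l,r-l)\).  Then
\[
 r_T+r_X+\partial_X(\nu F^++\nu^2G^+)=0,\qquad
 l_T-l_X+\partial_X(\nu F^-+\nu^2G^-)=0,
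\]
where
\begin{align*}
 F^+&=\tfrac34r^2-\tfrac12rl-\tfrac14l^2+\tfrac16(r-l)_{XX},\\
 F^-&=\tfrac14r^2+\tfrac12rl-\tfrac34l^2+\tfrac16(r-l)_{XX},\\
 G^\pm&=\tfrac12\bigl((r+l)(r-l)_X\bigr)_X+\tfrac1{15}(r-l)_{XXXX}
 \mp\tfrac14(r_X-l_X)^2.
\end{align*}
Write \(c_j=1+\nu v_j\), \(\xi=X-c_1T\), and \(\zeta=X+c_2T=\eps\theta\).  Here
\(v_1=\frac16+O(\nu)\).

The second wave is \((r,l)=(\nu\widetilde L,L)(\zeta)\).  By (S3) and the steady form of
\(\cE_2=0\), both \(L\) and \(\widetilde L\) are \(O(e^{-|\zeta|/2})\) with their
derivatives.  The tail is \((R,\nu\widetilde R)(\xi)\), a polynomial without constant term
in \(\mathsf s=A\nu^{-1}e^{-\xi}\), taken modulo \(\mathsf s^3\).  Estimates are understood
coefficient by coefficient in \(\mathsf s\).  The steady equations give
\(R=\mathsf s-\frac32\mathsf s^2+O(\nu)\) and
\begin{equation}
\begin{aligned}
 R''&=6v_1R-\tfrac92R^2+O(\nu),\\
 \widetilde R&=\tfrac18R^2+\tfrac1{12}R''+O(\nu)
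 =\tfrac12v_1R-\tfrac14R^2+O(\nu).
\end{aligned}
\label{eq:KdV}
\end{equation}

Add \(\nu(r_1,l_1)+\nu^2(r_2,l_2)\) to the sum of these two states.  The cross terms of
order \(\nu\) cancel if
\[
 r_1=\tfrac14\Bigl(RL+R'\!\int_{-\infty}^\zeta L\Bigr),\qquad
 l_1=\tfrac14\bigl(RL+L'\partial_\xi^{-1}R\bigr),
\]
where \(\partial_\xi^{-1}\mathsf s^n=-\mathsf s^n/n\).  At order \(\nu^2\) we need
\begin{equation}
\begin{aligned}
 2\partial_\zeta r_2&=(v_1\partial_\xi-v_2\partial_\zeta)r_1-\partial_X\Phi^+,\\
 -2\partial_\xi l_2&=(v_1\partial_\xi-v_2\partial_\zeta)l_1-\partial_X\Phi^-.
\end{aligned}
\label{eq:second}
\end{equation}
Here \(\partial_X=\partial_\xi+\partial_\zeta\), and \(\Phi^\pm\) collects the cross terms
of order \(\nu\) in \(F^\pm+\nu G^\pm\).  In particular,
\begin{align*}
 \Phi^+={}&\tfrac32R(\widetilde L+r_1)-\tfrac12Rl_1-\tfrac12Lr_1
 -\tfrac12L(\widetilde R+l_1)\\
 &+\tfrac16\partial_X^2(r_1-l_1)+\tfrac12(LR''-RL''+R'L').
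\end{align*}
Solve the second equation of \eqref{eq:second} with \(\partial_\xi^{-1}\), and the first by
\begin{equation}
 2r_2=-v_2r_1-\Phi^++\partial_\xi\int_{-\infty}^\zeta(v_1r_1-\Phi^+)\dd\zeta'.
 \label{eq:r2}
\end{equation}
All four corrections are \(O(e^{\zeta/2})\) as \(\zeta\to-\infty\).

Let \(m=\int L\dd\zeta\).  As \(\zeta\to+\infty\) we have \(r_1\to mR'/4\) and \(l_1\to0\).
By \eqref{eq:KdV}, up to \(O(\nu)\),
\[
 \Phi^+\to\tfrac14mv_1R',\qquad
 \Phi^-\to\tfrac14m\bigl(\tfrac12RR'+\tfrac16R'''\bigr)=\tfrac12m\widetilde R',
 \qquad l_2\to\tfrac14m\widetilde R'.
\]
The integrand in \eqref{eq:r2} thus tends to \(O(\nu)\).  Its integral is evaluated in
Table~\ref{tab:integrals}, with errors \(O(\nu(1+\zeta)+e^{-\zeta/2})\).

\begin{table}[htbp]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}ll@{}}
\toprule
Term in \(v_1r_1-\Phi^+\) & Integral, modulo constant multiples of \(R\)\\
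\midrule
\((v_1-\frac32R-\frac16\partial_\xi^2)r_1\) & \(-\frac3{16}mR^2\)\\
\(-\frac13\partial_\xi\partial_\zeta r_1-\frac16\partial_\zeta^2r_1\)
 & \(-\frac1{12}mR''\)\\
\(\frac12Rl_1\) & \(\frac18mR^2\)\\
\(\frac12Lr_1\) & \(\frac1{16}m^2R'\)\\
\(\frac12L\widetilde R\) & \(-\frac18mR^2\)\\
\(\frac16\partial_X^2l_1\) & \(\frac1{24}mR''\)\\
\(-\frac12(LR''-RL''+R'L')\) & \(-\frac12mR''\)\\
\(\frac12Ll_1-\frac32R\widetilde L\) & \(0\)\\
\bottomrule
\end{tabular}
\caption{Contributions accumulated as the tail crosses the second wave.}
\label{tab:integrals}
\end{table}

The entries sum to \(-\frac3{16}mR^2-\frac{13}{24}mR''+\frac1{16}m^2R'\).  By
\eqref{eq:KdV}, this equals \(\frac94mR^2+\frac1{16}m^2R'\) modulo a multiple of \(R\).  So,
for some \(\Delta=\nu m/4+O(\nu^2)\), the state behind the second wave is
\begin{equation}
 \boxed{r=R(\xi+\Delta)+\tfrac94m\nu^2RR',\qquad l=\nu\widetilde R(\xi+\Delta),}
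 \label{eq:tilt}
\end{equation}
up to \(O(\nu^3(1+\zeta)+e^{-\zeta/2})\).  The term \(RR'\) corresponds to the tilt found in
\cite{SM}.

Modulo \(\mathsf s^3\) we have \(RR'=-\mathsf s^2+O(\nu)\).  In unscaled variables this term
adds \(-\frac94m\nu\,\tau^2e^{-2\kappa\theta}\) to both \(\eta\) and \(q\).  Set
\[
 \cT=e^{-\Delta},\qquad
 W_0=-\tfrac94m\nu=-\tfrac94\eps\int\eta_2\dd x+O(\eps^4).
\]
Since \(\kappa_*=2\kappa+O(\eps^3)\), the state \eqref{eq:tilt} agrees, to the same accuracy
for \(\zeta=O(|\log\eps|)\), with
\[
 \tau\cT E_1+\tau^2\bigl(\cT^2E_2+W_0E[\kappa_*]\bigr).
\]
The latter solves \(\cE=0\) exactly modulo \(\tau^3\).

Put \(\zeta_0=12\log(1/\eps)\).  For \(|\zeta|\le\zeta_0\), define \(Z_n\) as the coefficient
of \(\tau^n\) in the expansion just constructed, including its stream function.  On
\(\zeta_0\le|\zeta|\le\zeta_0+1\), join it by fixed cutoffs to the exact left and right
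states in Lemma~\ref{lem:approx}.

The natural size of the coefficient of \(\tau^n\) is \(\nu^{1-n}e^{-n\kappa\theta}\).
Relative to this, the residual is \(O(\eps^6|\log\eps|^C)\) for \(|\zeta|\le\zeta_0+1\).
Beyond that region it comes only from \(Q_2\), and is \(O(e^{-(1/2-O(\nu))|\zeta|})\).  The
weight \(e^{|\zeta|/100}\) costs a factor \(\eps^{-0.12}\).  The two residuals are therefore
\(O_1(\eps^{11/2})\) and \(O_2(\eps^{7/2})\), which proves Lemma~\ref{lem:approx}.\qed

\begin{thebibliography}{99}
\small

\bibitem{AT} C.~J. Amick and J.~F. Toland, On solitary water-waves of finite
amplitude, \emph{Arch. Ration. Mech. Anal.} 76 (1981), 9--95.

\bibitem{BS} J.~G.~B. Byatt-Smith, The reflection of a solitary wave by a vertical
wall, \emph{J. Fluid Mech.} 197 (1988), 503--521.

\bibitem{CWW} R.~M. Chen, S.~Walsh, and M.~H. Wheeler, Existence and qualitative
theory for stratified solitary water waves, \emph{Ann. Inst. H. Poincar\'e C} 35
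(2018), 517--576.

\bibitem{CGHHS} W.~Craig, P.~Guyenne, J.~Hammack, D.~Henderson, and C.~Sulem,
Solitary water wave interactions, \emph{Phys. Fluids} 18 (2006), 057106.

\bibitem{CS} W.~Craig and P.~Sternberg, Symmetry of solitary waves, \emph{Comm.
Partial Differential Equations} 13 (1988), 603--633.

\bibitem{FD} F.~Fedele and D.~Dutykh, Hamiltonian form and solitary waves of the
spatial Dysthe equations, \emph{JETP Lett.} 94 (2011), 840--844.

\bibitem{FR} J.~D. Fenton and M.~M. Rienecker, A Fourier method for solving nonlinear
water-wave problems: application to solitary-wave interactions, \emph{J. Fluid Mech.}
118 (1982), 411--443.

\bibitem{IT} M.~Ifrim and D.~Tataru, No solitary waves in 2D gravity and capillary
waves in deep water, \emph{Nonlinearity} 33 (2020), 5457--5476.

\bibitem{Lannes} D.~Lannes, \emph{The Water Waves Problem: Mathematical Analysis and
Asymptotics}, American Mathematical Society, 2013.

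\bibitem{MM01} Y.~Martel and F.~Merle, Asymptotic stability of solitons for
subcritical generalized KdV equations, \emph{Arch. Ration. Mech. Anal.} 157 (2001),
219--254.

\bibitem{MM11} Y.~Martel and F.~Merle, Description of two soliton collision for the
quartic gKdV equation, \emph{Ann. of Math.} 174 (2011), 757--857.

\bibitem{MM15} Y.~Martel and F.~Merle, On the nonexistence of pure multi-solitons for
the quartic gKdV equation, \emph{Int. Math. Res. Not.} (2015), 688--739.

\bibitem{MMM} Y.~Martel, F.~Merle, and T.~Mizumachi, Description of the inelastic
collision of two solitary waves for the BBM equation, \emph{Arch. Ration. Mech. Anal.}
196 (2010), 517--574.

\bibitem{Max} T.~Maxworthy, Experiments on collisions between solitary waves,
\emph{J. Fluid Mech.} 76 (1976), 177--185.

\bibitem{MRT} M.~Ming, F.~Rousset, and N.~Tzvetkov, Multi-solitons and related
solutions for the water-waves system, \emph{SIAM J. Math. Anal.} 47 (2015), 897--954.

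\bibitem{MPQ} T.~Mizumachi, R.~L. Pego, and J.~R. Quintero, Asymptotic stability of
solitary waves in the Benney--Luke model of water waves, \emph{Differential Integral
Equations} 26 (2013), 253--301.

\bibitem{PS} R.~L. Pego and S.-M. Sun, Asymptotic linear stability of solitary water
waves, \emph{Arch. Ration. Mech. Anal.} 222 (2016), 1161--1216.  Numbering follows
arXiv:1009.0494.

\bibitem{PW} R.~L. Pego and M.~I. Weinstein, Asymptotic stability of solitary waves,
\emph{Comm. Math. Phys.} 164 (1994), 305--349.

\bibitem{Pr} J.~Pr\"uss, On the spectrum of \(C_0\)-semigroups, \emph{Trans. Amer.
Math. Soc.} 284 (1984), 847--857.

\bibitem{SW} G.~Schneider and C.~E. Wayne, The long-wave limit for the water wave
problem I.  The case of zero surface tension, \emph{Comm. Pure Appl. Math.} 53 (2000),
1475--1535.

\bibitem{SM} C.~H. Su and R.~M. Mirie, On head-on collisions between two solitary
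waves, \emph{J. Fluid Mech.} 98 (1980), 509--525.

\bibitem{SY} A.~J. Sutherland and S.~C. Yim, Six-wave scattering in Hamiltonian Dysthe
equations: Euler matching and integrability obstructions, arXiv:2609.23175 (2026).

\bibitem{Wr} J.~D. Wright, Corrections to the KdV approximation for water waves,
\emph{SIAM J. Math. Anal.} 37 (2005), 1161--1206.

\bibitem{ZS} V.~E. Zakharov and E.~I. Schulman, On additional motion invariants of
classical Hamiltonian wave systems, \emph{Physica D} 29 (1988), 283--320.

\end{thebibliography}

\end{document}
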